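\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\ih}{\tfrac{\ii}{2}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
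\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{center}
{\LARGE\bf Bound states and universality of superdiffusion\\[2mm] in the integrable $SU(N)$ chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}
\centerline{\bf Abstract}
\vspace{3mm}

This work deals with the long-time dynamics, at infinite temperature, of the integrable quantum chains with $SU(N)$ symmetry. The rank is arbitrary and the sites may carry any rectangular representation. It is proven that the charge transferred across a bond in time $t$ has size $t^{1/3+o(1)}$ and variance $t^{2/3+o(1)}$. The dynamical exponent is therefore $3/2$ in all these models, which establishes the superuniversality conjecture for them. It is further proven that, at fixed $N$, the space-time fluctuations on these scales do not depend on the representation, up to an explicit change of units. The analysis uses neither the string hypothesis nor any hydrodynamic assumption. It rests on a maximum principle, on the lattice that labels the bound states, for the singular values of fused monodromy matrices.

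\section*{Introduction}

The excitations of an integrable spin chain are magnons and their bound states, the strings. A central aim of the theory is to deduce the long-time behaviour of correlation functions from this particle content. For the XXZ chain at zero temperature, the individual terms of the form factor series are well understood. Their large-volume behaviour was found in \cite{KKMST} for particle-hole states, and by Kozlowski \cite{K} for states containing a bounded number of strings of bounded length. Long-time asymptotics were then extracted from the series, under hypotheses on its convergence \cite{K2}.

At non-zero temperature there is no bound on the number or on the length of the strings. If, moreover, the symmetry is non-abelian, the long strings are believed to determine the dynamical exponent itself. Simulations of the isotropic chain show that spin spreads over distances $t^{2/3}$, with a profile close to the Kardar--Parisi--Zhang (KPZ) scaling function \cite{Z,LZP}, and this exponent has been observed in experiments \cite{Wei,Google}. Gopalakrishnan and Vasseur \cite{GV} traced it to strings of length $t^{1/3}$, which were later identified with classical Landau--Lifshitz solitons \cite{Bul,DGIV}. The same behaviour was seen for higher spins and for other symmetry groups \cite{DM,Ye}. Ilievski, De Nardis, Gopalakrishnan, Vasseur and Ware \cite{IDGVW} argued that the exponent $z=3/2$ depends neither on the group nor on the representation, a property they called superuniversality. We refer to \cite{BGI} for a review and to \cite{UVGD} for recent hydrodynamic theories.

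The rigorous results in the literature do not reach the exponent. Prosen \cite{P} bounded the diffusion constant from below, and this bound was related to the curvature of the Drude weight in \cite{MKP}. A hydrodynamic evaluation of that curvature predicts a divergent diffusion constant for all spins and for the $SU(N)$ chains \cite{IDMP}. Doyon \cite{D} derived one-sided bounds on superdiffusion exponents from assumptions on space-time clustering.

The present paper proves superuniversality, at infinite temperature, for all the groups $SU(N)$ and all rectangular representations. It also proves a finer statement: two chains with the same symmetry have asymptotically the same multi-point fluctuations, and the ratio of their non-universal scales is given by an explicit formula.

No form factor series is summed. A string of type $a$ and length $s$ enters as an auxiliary line, which is transported along paths in space-time. The paths live in a lattice with many commuting time directions, in the spirit of Baxter's $Z$-invariance \cite{Bax} and of the light-cone discretisation \cite{DdV,VZP}. The main step combines the $T$-system \cite{KP,KNS} with the interpolation method of Stein and Hirschman, and yields a sub-mean-value inequality for the singular values of the transport operators. The linear operator in this inequality is the one of the infinite-temperature dressing equations \cite{IDMP,IDGVW}, and the use of auxiliary lines as probes of strings goes back to the string-charge duality \cite{IQDB}. The inequality allows one to replace the time evolution by shorter and shorter paths, until the transferred charge can be estimated directly.

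Section~\ref{S1} defines the models and states the results. Section~\ref{S2} collects the algebraic input, and Section~\ref{S3} constructs the transport operators. Section~\ref{S4} contains the maximum principle. Section~\ref{S5} converts it into bounds on the charge. The theorems are proven in Sections~\ref{S6} and~\ref{S7}. Two appendices contain a concentration estimate and some auxiliary bounds.

\section{The model and main results}\label{S1}

\subsection{The model}

Let $N\ge2$. For $1\le a\le N-1$ and $s\ge1$, let $V_{a,s}$ be the irreducible representation of $U(N)$ whose Young diagram has $a$ rows and $s$ columns. Each site of $\mathbb Z$ carries the same representation $V=V_{b,k}$. The square $V\otimes V$ is a multiplicity-free sum of irreducible components $\la$, with orthogonal projections $\Pi_\la$. The Hamiltonian is
\begin{equation}\label{ham}
H_V=\sum_{x}\mathsf h_{x,x+1},\qquad
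\mathsf h=\sum_\la\Big(\sum_{i=1}^{b}\sum_{l=1}^{J_i}\frac2l\Big)\Pi_\la ,\qquad J_i=\la_i-k+b-i .
\end{equation}
It is the logarithmic derivative of the rational $R$-matrix \cite{KRS,Mac}. For $V=\Cx^N$ one has $\mathsf h=1+\sP$, with $\sP$ the permutation. This is the Uimin--Lai--Sutherland chain. For $N=2$ one gets the Takhtajan--Babujian chain of spin $k/2$.

The state $\langle\cdot\rangle$ is the infinite-temperature state, and $\|X\|_p=\langle|X|^p\rangle^{1/p}$. Given a traceless Hermitian $N\times N$ matrix $Q$, let $Q_x$ be its action on the site $x$, and $Q_x(t)$ its Heisenberg evolution. The static susceptibility is defined by
\[
\langle Q_x^2\rangle=\chi_V\Tr Q^2,\qquad \chi_V=\frac{bk(N-b)(N+k)}{N(N^2-1)} .
\]
The main observable is the height function
\begin{equation}
\varphi_Q(x,t)=\sum_{0<y\le x}Q_y(t)+\int_0^t\ii[\mathsf h_{0,1},Q_0](t')\,\mathrm dt' ,
\end{equation}
where the sum means $-\sum_{x<y\le0}$ if $x<0$. Thus $\varphi_Q(0,t)$ is the charge transferred across one bond. The two-point function $C_V(x,t)=\langle Q_x(t)Q_0\rangle/\langle Q_0^2\rangle$ does not depend on $Q$, and charge conservation gives
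$\|\varphi_Q(0,t)\|_2^2=\langle Q_0^2\rangle\sum_x|x|\,C_V(x,t)$.

\subsection{The main results}

\begin{theorem}[Superuniversality of the exponent]\label{T1}
For every $N\ge2$, every rectangular $V$, every $Q\ne0$ and every $1\le p\le2$,
\[
\|\varphi_Q(0,t)\|_p=t^{1/3+o(1)}\qquad\text{and}\qquad\sum_{x\in\mathbb Z}|x|\,C_V(x,t)=t^{2/3+o(1)}\qquad\text{as } t\to+\infty .
\]
\end{theorem}

To compare two chains, introduce the height function in natural units,
\[
\Phi^V_Q(x,t)=\varphi_Q\big(\lfloor x/\chi_V\rfloor,\ t/\chi_V\big).
\]

\begin{theorem}[Universality of the fluctuations]\label{T2}
Let $V,V'$ be rectangular representations of the same $SU(N)$. There is $C>0$ such that, for all $T\ge2$, all $r\ge1$, all $Q_1,\dots,Q_r$ and all $|x_l|\le T^{3/4}$, $0\le t_l\le T$,
\[
\bigg|\Big\langle\prod_{l=1}^r e^{\ii T^{-1/3}\Phi^V_{Q_l}(x_l,t_l)}\Big\rangle-\Big\langle\prod_{l=1}^r e^{\ii T^{-1/3}\Phi^{V'}_{Q_l}(x_l,t_l)}\Big\rangle\bigg|\le C\,T^{-1/50}\sum_{l=1}^r\|Q_l\| .
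\]
The two products are taken in the same order.
\end{theorem}

\begin{cor}\label{C1}
For an interval $I=[x,x']$, let $B^V_I(t)=T^{-1/3}\big(\Phi^V_Q(x'T^{2/3},t)-\Phi_Q^V(xT^{2/3},t)\big)$. Then, for all intervals $I,I'$,
\[
\big\langle B^V_I(T)B^V_{I'}(0)\big\rangle-\big\langle B^{V'}_I(T)B^{V'}_{I'}(0)\big\rangle\longrightarrow0\qquad\text{as }T\to+\infty .
\]
\end{cor}

Consequently, if a scaling form $C_V(x,t)\simeq(\la_Vt)^{-2/3}f\big(x/(\la_Vt)^{2/3}\big)$ holds for one chain, in the sense of these covariances, then it holds for all chains with the same $N$, with the same $f$ and with $\la_V\propto\chi_V^{-1/2}$. For $N=2$ and spin $S$ this gives $\la_S/\la_{1/2}=\sqrt{3/(4S(S+1))}$. The existence of the scaling function is not proven here.

\subsection{Main notations}

\begin{itemize}
\item $\tr$ is the normalised trace, $\|X\|_p=(\tr|X|^p)^{1/p}$, and $\|X\|$ is the operator norm. We set $w_a=a(N-a)$ and $K(x)=1/(2\cosh\pi x)$, so that $\int K=1/2$.
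\item $T$ is a large parameter and $\eps>0$ is small and fixed. The constants $C,c_0>0$ may depend on $N,V,V',Q,\eps$ and may change from line to line. The relation $f\lesssim g$ means $f\le C(\ln T)^Cg$.
\item An isomorphism $X$ depending on a large integer $s$ is \emph{tame} if $\|X\|\,\|X^{-1}\|\le s^C$.
\item For a matrix $X$, invertible in the second formula, and $A\ge0$,
\[
\La(X)=\tr\,(\ln|X|)_+,\qquad \La_A(X)=\La(e^{-A}X)+\La(e^{-A}X^{-1})=\tr\big(\big|\ln|X|\big|-A\big)_+ .
\]
\end{itemize}
In dimension $n$ one has $\La(X)=\frac1n\max_{k\ge0}\ln\|\wedge^kX\|$. This implies Horn's inequality and its consequence
\begin{equation}\label{horn}
\La(XY)\le\La(X)+\La(Y),\qquad \La(YXY^{-1})\le\La(X)+\tr\big|\ln|Y|\big| .
\end{equation}
In particular, a tame conjugation changes $\La$ by at most $C\ln s$. The same formula shows that $\La(e^{-A(v)}X(v))$ is subharmonic if $X$ is holomorphic and $A$ is harmonic. Hence, if $X$ is bounded and holomorphic on $|\Im v|\le1/2$,
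\begin{equation}\label{three}
\La\big(X(0)\big)\le\int_\R K(x)\Big\{\La\big(X(x+\ih)\big)+\La\big(X(x-\ih)\big)\Big\}\,\mathrm dx .
\end{equation}

\section{The Lax operators at play}\label{S2}

\subsection{Products of two lines}

A \emph{module} $U$ is a finite-dimensional module over the Yangian of $\mathfrak{sl}_N$, endowed with a scalar product. It is described by a Lax operator $\sL_U(c)$ on $U\otimes\Cx^N$, which obeys the exchange relation with the $R$-matrix $c-c'+\ii\sP$. One has $\sL_{U\otimes U'}=\sL_U\sL_{U'}$. Morphisms intertwine the Lax operators up to a scalar function of $c$. The \emph{line} $V_{a,s}(u)$ is the module given by
\[
\sL(c)=u+c+\ii\E,\qquad \E=\sum_{k,l}E_{kl}\otimes e_{lk}-\frac{s-a}2 ,
\]
where the $E_{kl}$ are the generators of $\mathfrak{gl}_N$. The operator $\E$ is self-adjoint, with eigenvalues $\pm(s+a)/2$. The line is \emph{real} if $u\in\R$. Lines with $a=0$ or $a=N$ are trivial.

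Let $a\ge a'$. By the Littlewood--Richardson rule \cite{O}, $V_{a,s}\otimes V_{a',s'}$ is multiplicity-free. Its components are the diagrams $\la$ with at most $\min(N,a+a')$ rows such that
\begin{equation}\label{LR}
\la_i+\la_{a+a'+1-i}=s+s'\ \ (i\le a'),\qquad \la_i=s\ \ (a'<i\le a),\qquad\la_{a'}\ge\max(s,s').
\end{equation}
They are labelled by $J_1>\dots>J_{a'}\ge0$, where $J_i=\la_i-\max(s,s')+a'-i$. Set $\delta_0=(|a-a'|+|s-s'|)/2$.

Consider two such lines, in either order, with parameters $u_1,u_2$, and put $d=u_1-u_2$. Let $\Omega=\sum E^{(1)}_{kl}E^{(2)}_{lk}$ and $\mathbb A=\E_1-\E_2$. Since $\E_1^2$ and $\E_2^2$ are scalars, the anticommutator of $\E_1$ and $\E_2$ preserves the components. Their commutator equals $\frac12[\Omega,\mathbb A]$. Hence, for $\la\ne\mu$,
\begin{equation}\label{edge}
\Pi_\la\sL_1\sL_2\Pi_\mu=-\ih(d-\ii\delta)\,\Pi_\la\mathbb A\Pi_\mu,\qquad\delta=\tfrac12(\Omega_\la-\Omega_\mu).
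\end{equation}
For $\sL_2\sL_1$ the sign of $\delta$ is reversed and the diagonal blocks are the same. Call $(\mu,\la)$ an edge if $\Pi_\la\mathbb A\Pi_\mu\ne0$. The resulting graph is connected, because the two sets of generators act irreducibly. Along an edge, $\la-\mu$ is a root. By \eqref{LR}, exactly one label then changes, say from $J-1$ to $J$. Since $\Omega_\la$ is, up to a constant, the sum of the contents of $\la$, this gives $\delta=\delta_0+J$. Therefore $\sR(d)\sL_1\sL_2=\sL_2\sL_1\sR(d)$, where
\begin{equation}\label{Rmat}
\sR(d)\ \propto\ \sum_\la\Pi_\la\prod_i\prod_{l=1}^{J_i}\frac{d+\ii(\delta_0+l)}{d-\ii(\delta_0+l)} .
\end{equation}
This is the $R$-matrix of \cite{KRS,Mac}. It is normalised to $1$ on the top component. It is unitary for real $d$, and satisfies the Yang--Baxter equation and $\sR_{12}(d)\sR_{21}(-d)=1$. On $V\otimes V$ one has $\sR(0)=\sP$ and, up to a phase, $\sP\sR(d)=1-\ii d\,\mathsf h+\mathrm O(d^2)$.

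\subsection{Fusion}

The following classical facts will be used.

\begin{itemize}
\item[(F1)] A tensor product of lines is irreducible if $|\Im d|<1+\delta_0$ for each pair of its factors \cite{NT}.
\item[(F2)] In either order, $V_{a,s}(u-\ih)\otimes V_{a,s}(u+\ih)$ has exactly two composition factors \cite{KNS}, namely $V_{a,s+1}(u)\otimes V_{a,s-1}(u)$ and $V_{a+1,s}(u)\otimes V_{a-1,s}(u)$.
\item[(F3)] Let $V=V_{b,k}$ and $m=bk$. Number the boxes row by row, and let $\kappa_1,\dots,\kappa_m$ be their contents minus the mean content. Let $\Pi$ be the orthogonal projection of $(\Cx^N)^{\otimes m}$ onto the unique copy of $V$ in $(\mathrm{Sym}^k\Cx^N)^{\otimes b}$. For every module $U$ \cite{KRS,Mol},
\begin{equation}\label{fus}
\Pi\,\sL_1(c-\ii\kappa_1)\cdots\sL_m(c-\ii\kappa_m)=\sL_m(c-\ii\kappa_m)\cdots\sL_1(c-\ii\kappa_1)\,\Pi ,
\end{equation}
where the index refers to the factor $\Cx^N$. The restriction $L_{U,V}(c)$ of \eqref{fus} to $U\otimes V$ satisfies
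$\sR(c-c')L_{U,V}(c)L_{U,V'}(c')=L_{U,V'}(c')L_{U,V}(c)\sR(c-c')$. For $U=V_{1,1}(z)$, it is proportional to $z+c+\ii\E_V$.
\item[(F4)] The following $U(N)$-equivariant embedding and projections are morphisms \cite{KRS,Mol}:
\begin{gather*}
V_{a,s+1}(u)\hookrightarrow V_{a,s}(u-\ih)\otimes V_{a,1}(u+\tfrac{\ii s}2),\qquad
V_{a-1,1}(u)\otimes V_{1,1}(u+\tfrac{\ii a}2)\twoheadrightarrow V_{a,1}(u+\ih),\\
V_{a,1}(u+\tfrac{\ii(s+1)}2)\otimes V_{a,s}(u)\twoheadrightarrow V_{a,s+1}(u+\ih).
\end{gather*}
\end{itemize}

The analysis needs a metric version of (F2). Write $V_{a,s}\otimes V_{a,s}=\overline U\oplus\underline U$, where $\overline U$ gathers the components with $J_a\ge1$ and $\underline U$ those with $J_a=0$.

\begin{lemma}\label{LT}
The space $\overline U$ is a submodule of $V_{a,s}(u-\ih)\otimes V_{a,s}(u+\ih)$, and $\underline U$ is a submodule of the product in the opposite order. In both products, the composition factors carried by $\overline U$ and $\underline U$ are tamely isomorphic to the first and second module of {\rm(F2)}, respectively. The isomorphism from $V_{a,s+1}(u)\otimes V_{a,s-1}(u)$ onto the submodule $\overline U$ is a unitary map composed with
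\[
\sC=\sum_\la\Pi_\la\prod_{i=1}^a\sqrt{J_i(J_i+1)},\qquad J_i=\la_i-s+a-i .
\]
The components with $J_a=J$ have relative dimension at most $C(2J+1)/s^2$, and $\underline U$ has relative dimension
$\varpi_{a,s}=w_a/\big((s+a)(s+N-a)\big)$.
\end{lemma}

\Proof
The edges between $\overline U$ and $\underline U$ have $\delta=\pm1$, so that \eqref{edge} with $d=\mp\ii$ gives the two submodules. They are matched with the modules of (F2) by \eqref{LR}. On the component $\la$, an isomorphism equals a number $c_\la>0$ times an isometry. Consider an edge along which a label goes from $J-1$ to $J$. In the source, $d=0$, so the two opposite blocks \eqref{edge} have the same non-zero norm. In the target, their norms have the ratio $(J+1)/(J-1)$ if $d=-\ii$, and the inverse ratio if $d=\ii$. This ratio must equal $(c_\la/c_\mu)^2$. By connectedness, $c_\la^{\pm2}\propto\prod J_i(J_i+1)$, the product running over the non-zero labels. This proves tameness and the formula for $\sC$.

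Let $r=\min(a,N-a)$. Weyl's formula gives $\dim V_{a,s}\ge c_0s^{w_a}$ and $\dim\la\le C(2J_a+1)s^{2w_a-r-1}$. At most $Cs^{r-1}$ diagrams have a given $J_a$. The bound on the relative dimension follows. Finally, the hook-content formula gives
\begin{equation}\label{dim}
\frac{\dim V_{a,s+1}}{\dim V_{a,s}}=\frac{(s+N)!\,s!}{(s+a)!\,(s+N-a)!},
\end{equation}
whence the value of $\varpi_{a,s}$. \qed

\subsection{The normalisation and the profile}

Let $s$ be large and $h=(s+a)/2$. The quantum determinant of the line $V_{a,s}(u)$, that is, the fusion of $\sL(c),\sL(c-\ii),\dots,\sL(c-\ii(N-1))$ on $\wedge^N\Cx^N$, is the scalar \cite{Mol}
\[
\prod_{y\in\mathcal A}(u+c+\ii y),\qquad\mathcal A=\{h-l\}_{0\le l<a}\cup\{-h-l\}_{0\le l<N-a}.
\]
For $y>0$ put $n_y(u)=(\ii N)^{1/N}\,\Gamma\big(\frac{y-\ii u+N}N\big)/\Gamma\big(\frac{y-\ii u+N-1}N\big)$, and for $y<0$ put $n_y(u)=\overline{n_{1-N-y}(\bar u)}$. For $|y|$ large and $|\Im u|\le2|y|/3$,
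\begin{equation}\label{stir}
\prod_{l=0}^{N-1}n_y(u-\ii l)=u+\ii y,\qquad(\ln n_y)'(u)=\frac{1/N}{u+\ii y+\ii(N-1)/2}+\mathrm O\big(|u+\ii y|^{-3}\big).
\end{equation}
From now on, the Lax operator of $V_{a,s}(u)$ is divided by $\mathcal N(u+c)$, where $\mathcal N=\prod_{y\in\mathcal A}n_y$. The line $V_{1,1}(u+\ii h)$, for $h$ large, is normalised in the same way, with $\mathcal A=\{h+1\}\cup\{h-l\}_{1\le l<N}$. Trivial lines have $\sL=1$. All quantum determinants are then equal to $1$.

\begin{lemma}\label{LN}
A morphism between tensor products of normalised lines with $|\Im u|\le1$ intertwines their Lax operators up to a constant phase. Further, $L(u)=L_{V_{a,s}(u),V}(0)$ satisfies $L(\bar u)^\dagger=L(u)^{-1}$ and
\begin{equation}\label{local}
\big\|\ln|L(u+\ii y)|\big\|\le\frac{Cs}{s^2+u^2}\qquad\text{for }u\in\R,\ |y|\le1 .
\end{equation}
\end{lemma}

\Proof
Let $f$ be bounded and holomorphic in a wide horizontal strip, with $\prod_{l=0}^{N-1}f(c-\ii l)=1$. Then $f$ is $\ii N$-periodic, hence constant, and $|f|=1$. This applies to the scalar function attached to a non-zero morphism. It also applies to $\mathcal N(u)\overline{\mathcal N(\bar u)}/(u^2+h^2)$, which is therefore equal to $1$. This proves the unitarity relation for $V=\Cx^N$.

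For general $V$, take the inverse adjoint, at $\bar u$, of the product in the right-hand side of \eqref{fus}. Since $\kappa_{m+1-l}=-\kappa_l$, the result is the product in the left-hand side, conjugated by the reversal of the $m$ factors. This reversal acts on $V$ as a sign. Compressing to $V$ gives the claim. By \eqref{stir}, each factor in \eqref{fus} obeys the bound \eqref{local}. So does the restriction of their product. \qed

The \emph{profile} of $V$ is $\mu^V_{a,s}(u)=\tr\ln|L(u+\ih)|$, for $u\in\R$. The next lemma is the source of universality: at leading order, the profile sees $V$ only through $\chi_V$.

\begin{lemma}\label{LP}
The profile extends holomorphically to $|\Im u|\le s/10$, where it is bounded uniformly in $s$. With $\sigma=s/2$ and $u\in\R$,
\begin{equation}\label{prof}
\mu^V_{a,s}(u)=\chi_V\,w_a\,\frac{\sigma^2}{(u^2+\sigma^2)^2}+\mathrm O\big(|u+\ii\sigma|^{-3}\big).
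\end{equation}
\end{lemma}

\Proof
The components of $V_{a,s}\otimes V$ have highest weights $(s^a)+\nu$, where $\nu$ runs over the highest weights of $V$ for $\mathfrak{gl}_a\oplus\mathfrak{gl}_{N-a}$. On each of them, the operator \eqref{fus} before normalisation is a monic polynomial $\prod_{l=1}^m(u+\ii y_l)$. It can vanish only where one of the $m$ factors is singular. So $y_l=\varepsilon_l\sigma+\mathrm O(1)$ is real, with $\varepsilon_l=\pm1$. Hence $F=\tr\ln L$ is holomorphic on $|\Im u|\le s/5$, with $|F'|\le C/s$. Since $\mu^V_{a,s}(u)=\frac12\{F(u+\ih)-F(u-\ih)\}$, the first claim follows.

The sum $\sum_ly_l$ is the eigenvalue of $\sum_l\E_l$, which is $s\,n_\nu-m\sigma+\mathrm O(1)$ with $n_\nu=\nu_1+\dots+\nu_a$. Thus $\sum_l\varepsilon_l=2n_\nu-m$, and $\sum_ly_l$ has trace $m\tr\E$. Let $\ell(y)=\ln|u+\ii y|$. For $y=\varepsilon\sigma+\mathrm O(1)$,
\[
\ell(y+\tfrac12)-\ell(y)=\frac{\varepsilon\,\sigma^3}{(u^2+\sigma^2)^2}+\tfrac12\big(y+\tfrac14\big)\ell''(\sigma)+\mathrm O\big(|u+\ii\sigma|^{-3}\big).
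\]
As $L(u)$ is unitary, the profile is the trace of the sum of these increments over the $y_l$, minus the increment of the normalisation. By \eqref{stir}, the latter is a sum of the same increments, with weights $1/N$, over $y\in\mathcal A+\frac{N-1}2-\kappa_l$, $1\le l\le m$. There, the weighted sum of the signs is $2ma/N-m$, and that of the $y$'s is $m\tr\E$. The terms in $\ell''$ cancel, so that
\[
\mu^V_{a,s}(u)=\frac{2\sigma^3}{(u^2+\sigma^2)^2}\,\tr\Big(n_\nu-\frac{ma}N\Big)+\mathrm O\big(|u+\ii\sigma|^{-3}\big).
\]
By Weyl's formula, the component $\nu$ has dimension
$d_\nu\dim V_{a,s}\big\{1+\frac Ns(n_\nu-\frac{ma}N)+\mathrm O(s^{-2})\big\}$,
where $d_\nu$ is its dimension inside $V$. On $V$, the number $n_\nu-ma/N$ is the eigenvalue of a traceless $Q$ with $\Tr Q^2=w_a/N$. Hence $\tr(n_\nu-ma/N)=\chi_Vw_a/s+\mathrm O(s^{-2})$. \qed

\section{The holonomies}\label{S3}

\subsection{Letters and words}

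A \emph{letter} $[V,c]$ is a rectangular representation together with a real number. Only $\Cx^N$ and the representations of the chains under study are used. A \emph{word} is a finite combination of letters with integer coefficients. Its \emph{size} is the sum of the absolute values of these coefficients. It is \emph{positive} if none of them is negative.

Fix a finite reservoir of sites, each carrying a letter. To each ordering $\tau$ of the sites we attach a unitary operator $\cR_\tau$. It equals $1$ for a reference ordering, and it is multiplied on the left by $\sR_{yx}(c_y-c_x)$ when two adjacent sites $x,y$ become $y,x$. The Yang--Baxter equation makes this consistent.

A \emph{point} $\bp$ is a positive word contained in the reservoir. Choose an ordering $\tau$ whose first sites $x_1,\dots,x_n$ carry the letters of $\bp$, and set
\[
M_U(\bp)=\cR_\tau^{-1}L_{U,x_n}(c_{x_n})\cdots L_{U,x_1}(c_{x_1})\,\cR_\tau,\qquad
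\phi_Q(\bp)=\cR_\tau^{-1}\big(Q_{x_1}+\dots+Q_{x_n}\big)\cR_\tau .
\]
Exchanges among the first $n$ sites, or among the other ones, leave these operators unchanged. So does the exchange of $x_n$ and $x_{n+1}$ when they carry the same letter, because $\sR(0)=\sP$. The operators thus depend on $\bp$ only. Given a word $R$ and a base point $\bo$, the \emph{holonomy} and the \emph{transfer} are
\[
W_U^R=M_U(\bo+R)\,M_U(\bo)^{-1},\qquad\cJ^R_Q=\phi_Q(\bo+R)-\phi_Q(\bo).
\]
The base point and the reservoir are always taken large enough. When words are added, holonomies multiply and transfers add, with shifted base points. Morphisms of modules intertwine holonomies, up to a phase in the situation of Lemma~\ref{LN}.

\begin{lemma}\label{LH}
Up to a unitary conjugation independent of $U$ and $Q$, and up to tensoring with an identity, $W_U^R$ and $\cJ^R_Q$ depend neither on the base point nor on the reservoir. If $R$ has size $n$, then $\|\cJ^R_Q\|_q\le C\sqrt{qn}$ for $q\ge1$. If $F$ is a tensor product of real lines, then $W^R_{F\otimes U}$, $W^R_{U\otimes F}$ and $W_U^R$ have the same distribution of singular values.
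\end{lemma}

\Proof
Write $R=P-P'$ with $P,P'$ positive, and order the sites as $\bo-P',P,P',\dots$. Let $M_P$ and $M_{P'}$ be the products of Lax operators over the two blocks, and let $\cR$ be the unitary that exchanges the blocks. Then $M_{P'}M_P=\cR^{-1}M_PM_{P'}\cR$, so that, in this ordering,
\begin{equation}\label{hol}
W^R_U=M_P\,\cR^{-1}M_{P'}^{-1}\cR=M_{P'}^{-1}\cR^{-1}M_P\,\cR,\qquad
\cJ^R_Q=\sum_{x\in P}Q_x-\cR^{-1}\sum_{x\in P'}Q_x\,\cR .
\end{equation}
This gives the first claim and, by Khintchine's inequality, the second. The operators $M_P$ and $M_{P'}$ of a tensor product are the products of those of its factors, and those of $F$ are unitary. For $F\otimes U$ they stand on the outside in the first expression for $W$. For $U\otimes F$ they stand on the outside in the second. \qed

\subsection{The time evolution as a word}

In this subsection all letters have the same $V$, which is omitted. For $\omega=\sum n_l[x_l]$, put $\omega(c)=\sum n_l[cx_l]$. The numbers $\sum n_lx_l^j$ are the moments of $\omega$.

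Fix an integer $m\ge2/\eps$. Choose a word $\gamma=\sum_{l=0}^md_l[l]$ and an integer $D\ge1$ such that the moments of $\gamma$ of order $j\le m$ are $D\delta_{j,1}$. Given $c_*>0$ and $t\in Dc_*\mathbb N$, define
\[
\Gamma_c(t)=\frac t{Dc}\,\gamma(c),\qquad c=c_*,\ c_*/2,\ c_*/4,\dots
\]
This is a finite-difference approximation of $t\,\partial_c[c]$ at $c=0$. The word $\Gamma_c-\Gamma_{2c}$ is a multiple of $\omega(c)$, where $\omega=2\gamma(1)-\gamma(2)$ has vanishing moments up to order $m$.

\begin{prop}\label{PTrot}
For $c$ small, $\|\cJ_Q^{\Gamma_c-\Gamma_{2c}}\|\le Ctc^m$. Further, let $x_l\in\mathbb Z$ and $t_l\in Dc_*\mathbb N$ be fixed. As $c\to0$, the operators $\cJ_{Q_l}^{x_l[0]+\Gamma_c(t_l)}$, taken with a common base point, stay bounded, and their joint moments converge to those of the $\varphi_{Q_l}(x_l,t_l)$.
\end{prop}

\Proof
The first claim follows from Lemma~\ref{Lsmall} and the triangle inequality. The same lemma shows that $\Gamma_c(t)$ may be replaced by $\frac tc([c]-[0])$ at a cost $\mathrm O(tc)$, and that each further $[c]-[0]$ costs $\mathrm O(c)$.

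Take an ordering in which the base point ends in the middle of a long row of sites carrying $0,c,0,c,\dots$. Exchanging all adjacent pairs $(0,c)$ amounts to one layer of gates $\sP\sR(c)$. Repeating this produces a brickwork circuit. After $2t/c$ layers, the sites on the left of the bond $(x,x+1)$ form the point $\bo+x[0]+n([c]-[0])$, with $|n-t/c|\le|x|+1$. The value of $\phi_Q$ at this point is the charge on the left of that bond, evolved by the circuit. Its difference with $\phi_Q(\bo)$ is, up to $\mathrm O(c)$, a Riemann sum for $\varphi_Q(x,t)$ in which the Hamiltonian evolution is replaced by the circuit. Each bond has received $t/c$ gates $1-\ii c\,\mathsf h+\mathrm O(c^2)$. The Lieb--Robinson bound \cite{LR}, which is uniform in $c$, reduces the convergence to Trotter's formula on a finite chain. \qed

\section{Analysis of the string holonomies}\label{S4}

From now on, words have size at most $T^3$ and string lengths lie in $[T^\eps/2,2T^4]$. For $u\in\R$, define
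\[
X^R_{a,s}(u)=W^R_{V_{a,s}(u+\ii)},\qquad G^R_{a,s}(u)=\La\big(X^R_{a,s}(u)\big),\qquad G^R_{0,s}=G^R_{N,s}=0 .
\]
By \eqref{local}, a word of size $n$ has $\La_0(X^R_{a,s}(u))\le Cn/s$. This will be called the trivial bound.

\subsection{The maximum principle}

Introduce the averaging operator
\[
(\mathcal TG)_{a,s}=(1-\varpi_{a,s})\,K*\big(G_{a,s+1}+G_{a,s-1}\big)+\varpi_{a,s}\,K*\big(G_{a+1,s}+G_{a-1,s}\big),
\]
all functions being extended by zero to $a=0$ and $a=N$.

\begin{prop}\label{PKato}
For every word, $G^R_{a,s}\le(\mathcal TG^R)_{a,s}+Cs^{-2}\ln s$, with $C$ independent of the word.
\end{prop}

The size of the remainder matters, since the inequality is in effect iterated $s^2$ times. The first step is to split the extension (F2).

\begin{lemma}\label{Lsplit}
Let $U'=V_{a,s+1}(u+\ih)\otimes V_{a,s-1}(u+\ih)$ and $U''=V_{a+1,s}(u+\ih)\otimes V_{a-1,s}(u+\ih)$. For every real $A$,
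\[
\La\big(e^{-A}X^R_{a,s}(u)\big)\le(1-\varpi_{a,s})\,\La\big(e^{-A}\sC W^R_{U'}\sC^{-1}\big)+\varpi_{a,s}\,\La\big(e^{-A}W^R_{U''}\big)+Cs^{-2}\ln s .
\]
\end{lemma}

\Proof
Put $F=V_{a,s}(u)$. By Lemma~\ref{LH}, $X^R_{a,s}(u)$ may be replaced by the holonomy of $U=F\otimes V_{a,s}(u+\ii)\otimes F$. By Lemma~\ref{LT}, $U$ has the two submodules $U_1=\overline U\otimes F$ and $U_0=F\otimes\underline U$, of complementary dimensions.

The orthogonal projection from $U_0$ to $U_1^\perp=\underline U\otimes F\simeq U/U_1$ is a morphism. Up to tame isomorphisms, it maps $F\otimes U''$ to $U''\otimes F$. These modules are irreducible by (F1). So the map is a multiple of a product of at most two $R$-matrices \eqref{Rmat} with $d=-\ii/2$ and $\delta_0=1/2$, and these are tame. The partial traces of the projection onto $\underline U$ equal the scalar $\varpi_{a,s}$. Hence the squared singular values of our projection have mean $\varpi_{a,s}$, and all of them are at least $s^{-C}$.

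Thus the angle between $U_0$ and $U_1$ is at least $s^{-C}$. The natural map $Y$ from the orthogonal sum $U_1\oplus U_0$ to $U$ has its singular values in $[s^{-C},\sqrt2]$, and at most $2\dim U_0$ of them differ from $1$. Therefore $\tr|\ln|Y||\le Cs^{-2}\ln s$. Now apply \eqref{horn} to $W_U=Y(W_{U_1}\oplus W_{U_0})Y^{-1}$, remove the real lines by Lemma~\ref{LH}, and use Lemma~\ref{LT}. The tame identification of $\underline U$ with $U''$ costs $C\varpi_{a,s}\ln s$. \qed

\noindent{\it Proof of Proposition~\ref{PKato} --- \ }
Take $A=0$ in Lemma~\ref{Lsplit}. Shift the two parameters of $U''$ by $v$ and $-v$. On each of the lines $\Im v=\pm1/2$, one of the two factors is real and can be removed by Lemma~\ref{LH}. So \eqref{three} gives
$\La(W_{U''})\le K*(G_{a+1,s}+G_{a-1,s})(u)$.

The term with $U'$ needs more care, because $\sC$ cannot be discarded. Put
\[
U'(v)=V_{a,s+1}(u+\ih+v)\otimes V_{a,s-1}(u+\ih-v),\qquad\wt W(v)=\sC^{1-2\ii v}\,W_{U'(v)}\,\sC^{-1+2\ii v}.
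\]
At $v=x-\ii/2$, the conjugation is unitary and the first line is real. Hence $\La(\wt W(v))=G_{a,s-1}(u-x)$.

At $v=x+\ii/2$, the conjugating operator has modulus $\sC^2$. In terms of the labels of Lemma~\ref{LT}, formula \eqref{Rmat} telescopes to
\[
|\sR(2x+\ii)|\ \propto\ \sum_\la\Pi_\la\prod_i|2x+\ii J_i|\,|2x+\ii(J_i+1)| .
\]
So $\sC^{1-2\ii v}\propto Y\,\sR(2x+\ii)$, where $Y$ is diagonal and $\big|\ln|Y|\big|\le\sum_i4x^2/J_i^2$. By the dimension bound of Lemma~\ref{LT},
\[
\tr\big|\ln|Y|\big|\le Cx^2\sum_{J=1}^s\frac{2J+1}{s^2J^2}\le Cx^2\,\frac{\ln s}{s^2}.
\]
Conjugation by $\sR(2x+\ii)$ exchanges the two lines, after which the real one can be removed. Hence $\La(\wt W(v))\le G_{a,s+1}(u+x)+Cx^2s^{-2}\ln s$. It remains to apply \eqref{three} to $\wt W$. \qed

\begin{cor}\label{Cmax}
Let $B_{a,s}(u)\ge0$ satisfy $B\ge\mathcal TB$ for $s_-<s<s_+$. If $G^R\le B$ for $s=s_\pm$, then $G^R\le B+C\ln T$ for $s_-\le s\le s_+$.
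\end{cor}

\Proof
One has $w_a-(\mathcal Tw)_{a,s}=\varpi_{a,s}\ge c_0s^{-2}$. Hence, for $C$ large, the finite numbers $\Delta_{a,s}=\sup_u(G^R-B-Cw_a\ln T)_+$ satisfy $\Delta\le\mathcal T\Delta$. They vanish on the boundary of a finite rectangle, so they vanish inside it. \qed

Constants satisfy $B\ge\mathcal TB$. A direct computation, which uses $K*\cosh(2\theta u)=\cosh(2\theta u)/(2\cos\theta)$, shows that so do
\begin{equation}\label{barr}
w_a\,s(s+N)\qquad\text{and}\qquad w_a\cos\Big(\frac s{s_+}\Big)\cosh\Big(\frac{2(u-u_0)}{s_+}\Big).
\end{equation}

\subsection{The boundary data}

For $R=\sum n_l[V_l,c_l]$, define a mean and a variance by
\[
\mu^R_{a,s}(u)=\sum_ln_l\,\mu^{V_l}_{a,s}(u+c_l),\qquad v^R_s(u)=\sum_l\frac{|n_l|\,s^2}{(s^2+(u+c_l)^2)^2}.
\]

\begin{prop}\label{Papr}
One has $\La\big(e^{-A}X^R_{a,s}(u)\big)\le C\ln T$, and in particular $G^R_{a,s}(u)\le A+C\ln T$, for
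\[
A=2\Big(\max_{\substack{1\le a'<N\\|s'-s|\le1}}\mu^R_{a',s'}(u)+C\ln^2T\sqrt{1+v^R_s(u)}\Big)_+ .
\]
\end{prop}

\Proof
Use Lemma~\ref{Lsplit}, and discard $\sC$ at a cost $C\ln s$. By \eqref{hol}, each of $W_{U'}$ and $W_{U''}$ is a product of unitaries and of the operators $M_P$ and $M_{P'}^{-1}$ of at most two lines with parameter $u+\ii/2$. Lemma~\ref{Lconc} and \eqref{horn} give the claim. \qed

\section{Analysis of the fundamental holonomy}\label{S5}

The transfers are read off from the line $V_{1,1}(z)$. Up to a scalar, its Lax operator for the letter $[V_{b,k},c]$ is
\begin{equation}\label{Lhat}
\wh L=\exp\big\{\ii\theta(z+c)\,(\E_V-\tr\E_V)\big\},\qquad\theta(z)=\frac1\kappa\arctan\frac\kappa z,\quad\kappa=\frac{b+k}2 .
\end{equation}
The branch of $\theta$ only affects a phase. Near infinity and for $z>0$ we take the principal one. Let $\wh M(\bp;z)$ and $\wh W^R(z)$ be built from \eqref{Lhat}. They are unitary for real $z$, and $\tr\ln|\wh W^R|=0$. At infinity,
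\begin{equation}\label{infty}
\wh W^R(z)=1+\frac\ii z\,\mathbb J+\mathrm O(z^{-2}),\qquad\mathbb J=\sum_{k,l}e_{lk}\otimes\cJ^R_{e_{kl}-\delta_{kl}/N}.
\end{equation}

\subsection{Reduction to the string holonomies}

The next lemma is a quantitative form of Baxter's $TQ$ relation.

\begin{lemma}\label{LTQ}
Let $h$ be a large integer, $A\ge0$, and $D_{a,s}=\La_A(X^R_{a,s})$. Then
\[
\La_{2A}\big(\wh W^R(u+\ii h)\big)\le4\max_{a,\ |s-2h|\le N}(K*D_{a,s})(u)+C\ln h .
\]
\end{lemma}

\Proof
Let $F_a=V_{a,2h-a}(u)$, $\mathbb F=F_1\otimes\dots\otimes F_{N-1}$ and $U=\mathbb F\otimes V_{1,1}(u+\ii h)\otimes\mathbb F$. Inside each copy of $\mathbb F$, the lines can be reordered by unitary morphisms. We shall construct a tame isomorphism from $U$ onto a direct sum of products of lines.

Fix $1\le a\le N$ and put $s=2h-a$. The composition of the three maps of (F4) is a morphism of norm at most $1$,
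\[
F_{a-1}\otimes V_{1,1}(u+\ii h)\otimes F_a\longrightarrow V_{a-1,s}(u-\ih)\otimes V_{a,s+1}(u+\ih).
\]
It does not vanish on the product of the two highest vectors with the basis vector $e_a$ in the middle. Adding the remaining real lines on both sides gives a non-zero morphism $\Psi_a:U\to Z_a$. By (F1), $Z_a$ is irreducible. Its highest weight is $\xi+e_a$, where $\xi$ is that of $\mathbb F\otimes\mathbb F$, so the $Z_a$ are pairwise non-isomorphic. By \eqref{dim},
\[
\frac{\dim Z_a}{\dim U}=\frac{2h+N+1-2a}{2hN},
\]
and these numbers add up to $1$. Hence $\Psi=\oplus_a\Psi_a$ is an isomorphism. We identify $Z_a$ with the corresponding summand of $U$. Tameness follows from two estimates.

\smallskip
\emph{The projections onto the summands.} Bring the two copies of $F_a$, $a<N$, next to the middle line, and let $\E_L,\E_R$ be the operators $\E$ of the left and right pairs. By \eqref{edge}, $\mathcal F_a=\ker(\E_L-h)$ and $\mathcal G_a=\ker(\E_R+h)$ are submodules. They have complementary dimensions, and $\mathcal F_a$ has relative dimension $\frac12+\frac{\tr\E_L}{2h}=\frac{a(2h+N-a)}{2hN}$. All weights of $\mathcal G_a$ are at most $\xi+e_{a+1}$. So $\mathcal G_a$ contains none of $Z_1,\dots,Z_a$, and by counting dimensions $\mathcal G_a=Z_{a+1}\oplus\dots\oplus Z_N$.

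An eigenvalue of $\E_L+\E_R$ is the content of a box that can be added to a component $\la$ of $F_a\otimes F_a$, minus $s-a$. It could only vanish for the box $(a+1,s+1)$, and this box cannot be added because $\la_a+\la_{a+1}=2s$. Hence $\|(\E_L+\E_R)^{-1}\|\le1$. The operator
\[
\mathcal P_a=(\E_L+\E_R)^{-1}(\E_R+h)
\]
equals $1$ on $\mathcal F_a$ and $0$ on $\mathcal G_a$. So $\mathcal F_a=Z_1\oplus\dots\oplus Z_a$. With $\mathcal P_0=0$ and $\mathcal P_N=1$, the projection onto $Z_a$ along the other summands is $\mathcal P_a-\mathcal P_{a-1}$, and its norm is at most $4h$.

\smallskip
\emph{A right inverse of $\Psi_a$.} In $V_{a-1,s}\otimes\wedge^{a-1}\Cx^N\otimes\Cx^N\otimes V_{a,s}$, let $p$ be the projection of the first two factors onto $V_{a-1,s+1}$, and $p'$ that of the last three onto $V_{a,s+1}$. The squared non-zero singular values of $\Psi_a$ are eigenvalues of $p'pp'$. Both $p$ and $p'$ are products of spectral projections of operators of the type $\Omega$, each of which has boundedly many eigenvalues, all integers of size $\mathrm O(s)$. So there is an integer $\mathsf q\le s^C$ such that $\mathsf q\,p'pp'$ is a polynomial with integer coefficients in the generators, and therefore preserves a lattice. The spaces of highest vectors of a given weight are rational and have bounded dimension, since $V_{a-1,s}\otimes V_{a,s}$ is multiplicity-free. On each of them, the non-zero eigenvalues of $\mathsf q\,p'pp'$ lie in $]0,\mathsf q]$ and their product is an integer. Each of them is thus at least $s^{-C}$. Hence $\Psi_a$ has a right inverse of norm at most $s^C$.

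\smallskip
Composing this right inverse with $\mathcal P_a-\mathcal P_{a-1}$ gives the restriction of $\Psi^{-1}$ to $Z_a$. So $\Psi$ is tame. By Lemmas~\ref{LN} and~\ref{LH}, the holonomy $W$ of the normalised line $V_{1,1}(u+\ii h)$ satisfies
\[
\La_A(W)\le\max_a\La_A\big(W^R_{V_{a-1,s}(u-\ii/2)\otimes V_{a,s+1}(u+\ii/2)}\big)+C\ln h .
\]
Shift both parameters by $v$ and apply \eqref{three} to the holonomy and to its inverse. On each boundary, one line is real. The holonomy of $V_{a,s}(u-\ii)$ is the inverse adjoint of $X^R_{a,s}(u)$. So each term in the maximum is at most $K*(D_{a-1,s}+D_{a,s+1})(u)$. Finally, $|\wh W|=e^{-\tr\ln|W|}|W|$, and Jensen's inequality gives $\La_{2A}(\wh W)\le2\La_A(W)$. \qed

\subsection{From holonomies to transfers}

\begin{prop}\label{PBern}
Let $R$ have size at most $n$ and letters with $|c|\le\varrho$. Let $T^\eps\le h\le T$ be an integer, let $A\ge1$, and assume that $\La_A(X^R_{a,s}(u))\lesssim1$ for all $a$, all $|s-2h|\le N$ and all $u$ in an interval $I$.
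\begin{itemize}
\item[i)] If $I=\R$ and $\varrho\le h$, then $\|\cJ^R_Q\|_1\lesssim Ah$ and $\|\cJ_Q^R\|_2^2\lesssim A^2h^2+h\sqrt n$.
\item[ii)] If $x\in\R$, $|x|\ge\varrho+h\ln^2T$ and $I\supset[x-2h\ln^2T,x+2h\ln^2T]$, then $\|\partial_x\wh W^R(x)\|_1\lesssim A/h$.
\end{itemize}
\end{prop}

\Proof
For $A'\ge0$, put $g_{A'}(z)=\La_{A'}(\wh W^R(z))$. This function vanishes on $\R$. It is subharmonic in the upper half-plane away from the points $\zeta=-c+\ii\kappa$ attached to the letters. By \eqref{Lhat}, $g_{A'}(z)\le\sum_\zeta\ln\big|\frac{z-\bar\zeta}{z-\zeta}\big|$, with multiplicities. Hence, in the strip $0<\Im z<h$,
\begin{equation}\label{strip}
g_{A'}(z)\le\int_\R\mathsf p(z,u)\,g_{A'}(u+\ii h)\,\mathrm du+\sum_\zeta\mathsf g(z,\zeta),
\end{equation}
where $\mathsf p$ and $\mathsf g$ are the Poisson kernel and the Green function of the strip. Both decay like $e^{-\pi r/h}$ in the horizontal distance $r$, and so do their normal derivatives on $\R$. In view of the trivial bounds, distances larger than $h\ln^2T$ contribute less than any power of $T$. By Lemma~\ref{LTQ}, $g_{2A}(u+\ii h)\lesssim1$ for all $u$ in case i), and for $|u-x|\le h\ln^2T$ in case ii).

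In case ii), one gets $g_0(u+\ii h)\lesssim A$ on that range. Take the normal derivative of \eqref{strip} at $x$, with $A'=0$. On the left, $g_0(x+\ii y)=y\,\|\partial_x\wh W^R(x)\|_1+o(y)$. On the right, the derivative of the Poisson kernel has mass $1/h$. This proves ii).

In case i), the maximum principle gives $g_{2A}\lesssim1$ on $\Im z\ge h$. Together with \eqref{strip}, this shows that $g_{2A}\lesssim1$ on the half-circle of radius $r=3h\ln^2T$. Let $\eta(z)$ be the harmonic measure of this half-circle, seen from the exterior region. The function $\La_{2A\eta(z)}(\wh W^R(z))$ is bounded and subharmonic there, so it is $\lesssim\eta(z)$. Take $z=\ii y$, multiply by $y$ and let $y\to+\infty$. Since $y\,\eta(\ii y)\to4r/\pi$, the expansion \eqref{infty} gives
\[
\tr\big(|\mathbb J|-3Ar\big)_+\lesssim h .
\]
By convexity, the same bound holds for the diagonal entries of $\mathbb J$, that is, for $\cJ=\cJ^R_Q$ with $Q=e_{kk}-1/N$. This gives the $L^1$ estimate. By Lemma~\ref{LH} with $q=\ln T$, the part of the spectrum of $|\cJ|$ above $\sqrt n\ln T$ contributes at most $1$ to $\|\cJ\|_2^2$. Hence
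$\|\cJ\|_2^2\lesssim A^2r^2+\sqrt n\,\tr(|\cJ|-3Ar)_+$.
Any other $Q$ is conjugate to a linear combination of these ones. \qed

\section{The upper bound and universality}\label{S6}

\subsection{Words with a small profile}

\begin{prop}\label{Pcomp}
Let $n\le T^2$ and let $\rho$ be an integer with $T^\eps\le\rho\le\sqrt n$. Let $R$ have size at most $n$ and letters with $|c|\le\rho$. Assume that $|\mu^R_{a,s}(u)|\le1$ for all $a$, all $u$ and $|s-\rho|\le1$. Then
\[
\|\cJ^R_Q\|_1\lesssim(\rho\sqrt n)^{1/2},\qquad\|\cJ^R_Q\|_2\lesssim(\rho n)^{1/3},\qquad
\|\partial_x\wh W^R(x)\|_1\lesssim\frac1x+\frac{\rho\sqrt n}{x^3},
\]
the last bound holding for $\rho\ln^4T\le x\le T$.
\end{prop}

\Proof
We dominate both $R$ and $-R$ by a positive word. Let $Y=\rho\sqrt n\ln^3T$ and
\[
S=\sum_{k\in\mathbb Z}\Big\lfloor\frac Y{1+k^2}\Big\rfloor\,[\Cx^N,k\rho].
\]
Keeping only the $k$ closest to $-u/\rho$ gives $v^S_\rho(u)\ge c_0Y/(\rho^2+u^2)-1$. For $|s-\rho|\le1$, the remainders in \eqref{prof} add up, over the letters of $S$, to at most $CY/(\rho(\rho^2+u^2))$. Hence
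\[
\mu^S_{a,s}(u)\ge c_0v^S_\rho(u)-1,\qquad\sqrt{v^R_\rho(u)}\le\frac{C\rho\sqrt n}{\rho^2+u^2}\le C\,\frac{1+v^S_\rho(u)}{\ln^3T}.
\]
For the words $\pm R-S$, the threshold $A$ of Proposition~\ref{Papr} is therefore $\mathrm O(\ln^4T)$ on the line $s=\rho$. So $G^{\pm R-S}\lesssim1$ on this line. The trivial bound gives the same on the line $s=\lfloor T^4\rfloor$. By Corollary~\ref{Cmax}, $G^{\pm R-S}_{a,s}\lesssim1$ for all $s$ in between.

For $s\ge\rho$, both $\mu^S_{a,s}$ and $v^S_s$ are at most $CY/s^2$. So Proposition~\ref{Papr} gives $\La(e^{-A}X^S_{a,s})\lesssim1$ with $A\lesssim1+Y/s^2$. Writing $\pm R=(\pm R-S)+S$ and using \eqref{horn}, we obtain
\[
\La_A\big(X^R_{a,s}(u)\big)\lesssim1\qquad\text{for some }A\lesssim1+\rho\sqrt n/s^2 .
\]
The three bounds follow from Proposition~\ref{PBern}, with $h$ the integer part of $(\rho\sqrt n)^{1/2}$, of $\rho^{2/3}n^{1/6}$ and of $x/\ln^3T$, respectively. In each case $h\ge\rho$. \qed

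Let $t\le CT$ and $T^{-\eps}\le c\le T^{1/3-\eps}$. The word $R_c=\Gamma_c(t)-\Gamma_{2c}(t)$ has size at most $n=CT/c$. Take $\rho=\lceil T^\eps\max(c,1)\rceil$. The moments of $R_c$ vanish up to order $m$. Taylor's formula and Lemma~\ref{LP} thus give $|\mu^{R_c}_{a,s}|\le Cn\,T^{-\eps(m+1)}\le1$ for $|s-\rho|\le1$. Proposition~\ref{Pcomp} applies and yields, with $y_c=T^{2\eps}\sqrt{T\max(c,1)}$,
\begin{equation}\label{step}
\|\cJ^{R_c}_Q\|_1\lesssim\sqrt{y_c},\qquad\|\cJ^{R_c}_Q\|_2\lesssim T^{1/3+\eps},\qquad\|\partial_x\wh W^{R_c}(x)\|_1\lesssim\frac1x+\frac{y_c}{x^3}.
\end{equation}
There are $\mathrm O(\ln T)$ dyadic values of $c$ in this range. By Proposition~\ref{PTrot}, the smaller ones satisfy
\begin{equation}\label{UV}
\sum_{c<T^{-\eps}}\|\cJ_Q^{R_c}\|\le C .
\end{equation}

\subsection{Proof of the upper bound in Theorem~\ref{T1}}

Take $T=t$. Choose $c_*$ between $\frac12T^{1/3-\eps}$ and $T^{1/3-\eps}$ such that $t\in Dc_*\mathbb N$. The word $\Gamma_{c_*}(t)$ has size at most $CT^{2/3+\eps}$, so Lemma~\ref{LH} gives $\|\cJ_Q^{\Gamma_{c_*}}\|_2\le CT^{1/3+\eps}$. Adding \eqref{step} and \eqref{UV} gives $\|\cJ_Q^{\Gamma_c}\|_2\lesssim T^{1/3+\eps}$, uniformly in $c\le c_*$. By Proposition~\ref{PTrot}, $\|\varphi_Q(0,t)\|_2\lesssim t^{1/3+\eps}$. \qed

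\subsection{Proof of Theorem~\ref{T2} and of Corollary~\ref{C1}}

By linearity, one may assume $\|Q\|\le1$ in the estimates below. Take $c_*=T^{1/4}$. Given $(x,t)$, put $x_V=\lfloor x/\chi_V\rfloor$, and round $t/\chi_V$ down to $t_V\in Dc_*\mathbb N$. The current is bounded, so this changes the height function by at most $CT^{1/4}$ in norm. Set
\[
P_c^V=x_V[V,0]+\Gamma^V_c(t_V),
\]
and define $P^{V'}_c$ likewise. All these words are placed in one reservoir, with one base point.

The word $R=P^V_{c_*}-P^{V'}_{c_*}$ has size at most $n=CT^{3/4}$. At each value of the parameter $c$, its coefficients satisfy $\chi_Vn_V+\chi_{V'}n_{V'}=\mathrm O(1)$. The leading terms of \eqref{prof} thus cancel up to $\mathrm O(s^{-2})$. With $\rho=\lceil T^{1/4+\eps}\rceil$, one gets $|\mu^R_{a,s}|\le C\rho^{-2}+Cn\rho^{-3}\le1$ for $|s-\rho|\le1$. By Proposition~\ref{Pcomp}, $\|\cJ_Q^R\|_1\lesssim T^{5/16+\eps}$. Adding \eqref{step} and \eqref{UV} for each of the two chains gives
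\begin{equation}\label{couple}
\big\|\cJ_Q^{P^V_c}-\cJ_Q^{P_c^{V'}}\big\|_1\lesssim T^{5/16+\eps},\qquad\text{uniformly in }c\le c_* .
\end{equation}
For self-adjoint operators, $\|e^{\ii A}-e^{\ii B}\|_1\le\|A-B\|_1$. Replace the $r$ factors one at a time, and let $c\to0$ by Proposition~\ref{PTrot}. Since $\frac13-\frac5{16}=\frac1{48}$, Theorem~\ref{T2} follows for $\eps$ small.

The discrete counterparts of the $B^V_I$ are normalised sums of independent centred variables, so they are bounded in $L^4$. By \eqref{couple}, those of the two chains merge in $L^1$, hence in $L^2$. This proves Corollary~\ref{C1}. \qed

\section{The lower bound}\label{S7}

By \eqref{couple}, it suffices to treat $V=\Cx^N$, which is omitted from the letters. The map $Q\mapsto\|\varphi_Q(0,t)\|_1$ is an $SU(N)$-invariant seminorm, and the conjugates of any $Q\ne0$ span the traceless Hermitian matrices. So it suffices to bound its maximum over a basis. We exhibit an observable which is carried over a distance slightly larger than $t^{2/3}$, and which is a regular function of block charges.

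Take $T=t$, fix $\delta>0$ small, and put
\[
\eps=\delta/10,\qquad q=t^\delta,\qquad z_0=(t/q^{16})^{1/3},\qquad Y=\lfloor4t/z_0\rfloor=\lfloor4q^{16}z_0^2\rfloor .
\]
Choose $c_*$ between $z_0/(2q^4)$ and $z_0/q^4$ with $t\in Dc_*\mathbb N$. Let $\Gamma=\Gamma_c(t)$, where $c$ is the smallest of the values $2^{-j}c_*$ that are at least $T^{-\eps}$. By \eqref{UV} and Proposition~\ref{PTrot}, $\|\cJ_Q^\Gamma\|_1\le\|\varphi_Q(0,t)\|_1+C$.

\subsection{Ballistic motion at a real spectral parameter}

\begin{lemma}\label{Lball}
For real $x$ with $|x-z_0|\le z_0/q^3$, one has $\|\partial_x\wh W^{\Gamma+Y[0]}(x)\|_1\lesssim q^7/z_0$.
\end{lemma}

\Proof
On $\R$ the holonomies are unitary, so this norm is subadditive in the word. One has $y_c\le T^{2\eps}q^6z_0^2$ for $c\le c_*$. By \eqref{step}, the words $R_c$ whose sum is $\Gamma-\Gamma_{c_*}$ satisfy the bound. It remains to treat $R=\Gamma_{c_*}+Y[0]$, which has size at most $Cq^{20}z_0^2$.

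Let $s_-=\lfloor z_0/q^{10}\rfloor$ and $s_+=\lfloor z_0/q^2\rfloor$. Let $s\le s_++1$ and $|u-z_0|\le s_+\ln^2T$. With $f(u)=\sigma^2/(u^2+\sigma^2)^2$, formula \eqref{prof} and a Taylor expansion give
\[
|\mu^R_{a,s}(u)|\le C|tf'(u)+Yf(u)|+Cq^{12}\frac{s^2}{z_0^2}+C\frac{q^{20}}{z_0}\lesssim1+q^{14}\frac{s^2}{z_0^2}.
\]
Here we used $|Y-4tu/(u^2+\sigma^2)|\lesssim q^{14}z_0^2$. Also $v^R_s(u)\le Cq^{20}s^2/z_0^2$. On this range of $u$, Proposition~\ref{Papr} thus gives $G^{\pm R}_{a,s_-}\lesssim1$ and $G^{\pm R}_{a,s_+}\lesssim q^{10}$. Outside this range, the trivial bound is smaller than the second function in \eqref{barr}, taken with $u_0=z_0$.

Apply Corollary~\ref{Cmax}, with $B$ the sum of that function, of a constant, and of a multiple of the first function in \eqref{barr}. It gives
\[
\La_0\big(X^R_{a,s}(u)\big)\lesssim1+q^{14}s^2/z_0^2\qquad\text{for }s_-\le s\le s_+,\quad|u-z_0|\le s_+ .
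\]
Proposition~\ref{PBern} ii), with $h=\lfloor z_0/q^7\rfloor$ and $A=1$, concludes the proof. \qed

\subsection{Proof of the lower bound in Theorem~\ref{T1}}

Put $z'=z_0+z_0q^{-8}\ln T$. For a point $\bp$, define the unitary operator $\mathcal O(\bp)=\wh M(\bp;z_0)^\dagger\wh M(\bp;z')$. Let $\bp_x=\bo+x[0]$ and $\bp_x'=\bo+\Gamma+x[0]$. These points represent the chain at times $0$ and $t$. By Lemma~\ref{Lball}, $\|\mathcal O(\bp'_{x+Y})-\mathcal O(\bp_x)\|_1\lesssim1/q$. Hence the operators
\[
Z=\mathcal O(\bp_Y)\,\mathcal O(\bp_0)^{-1},\qquad Z'=\mathcal O(\bp'_{2Y})\,\mathcal O(\bp'_Y)^{-1}\qquad\text{satisfy}\qquad\|Z-Z'\|_1\to0 .
\]

Let $M(z)$ be the product of $Y$ Lax operators \eqref{Lhat} with $c=0$. In an ordering where $\bp_0$ is followed by $2Y$ such sites, $Z$ is the operator $M(z_0)^\dagger M(z')$ of the sites $1,\dots,Y$, conjugated by $\wh M(\bp_0;z_0)$. In an ordering where $\bp_0'$ is followed by $2Y$ such sites, $Z'$ is the same operator for the sites $Y+1,\dots,2Y$, conjugated by $\wh M(\bp'_Y;z_0)$. In both cases, the conjugating operator does not act on the sites $Y+1,\dots,2Y$.

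Let $O$ be the normalised auxiliary trace of $M(z_0)^\dagger M(z')$. Define $\wt O$ in the same way from the approximations $\wt M$ of Lemma~\ref{Lover}, with blocks of length at most $\ell=\lfloor z_0^2/q^{17}\rfloor$. Then $\|\wt O\|\le1$ and $\|O-\wt O\|_2\le Cq^{-1/2}$. Let $B$ and $B'$ be the operator $\wt O^\dagger$ of the sites $Y+1,\dots,2Y$ in the first and in the second ordering. Then
\[
\tr(BZ)=\tr\wt O^\dagger\,\tr O,\qquad\tr(B'Z')=\tr(\wt O^\dagger O).
\]
By Lemma~\ref{Lover}, $\tr O\to0$ and $\|O\|_2^2\ge N^{-2}$. Hence $\|B-B'\|_1\ge\frac12N^{-2}$ for $t$ large.

On the other hand, $B$ and $B'$ are built from at most $Cq^{33}$ exponentials of block charges, with coefficients $\mathrm O(1/z_0)$. The charges of one block in the two orderings differ by two transfers $\cJ^\Gamma_Q$. So $\|B-B'\|_1\le Cq^{33}z_0^{-1}\max_Q\|\cJ^\Gamma_Q\|_1$, with $Q$ running over a basis. Therefore
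\[
\max_Q\|\varphi_Q(0,t)\|_1\ge c_0z_0q^{-33}-C\ge t^{1/3-39\delta}
\]
for all large $t$. Since $\delta$ is arbitrary and $\|\cdot\|_1\le\|\cdot\|_p\le\|\cdot\|_2$, Theorem~\ref{T1} is proven. \qed

\section{Conclusion}

At infinite temperature, all the chains \eqref{ham} have the dynamical exponent $3/2$. At fixed $N$, their fluctuations coincide asymptotically once space and time are multiplied by the static susceptibility. Both results come from Proposition~\ref{PKato}, which turns the linear dressing equation for the strings into an inequality valid for any word. The representation carried by the sites enters that analysis only through the profile \eqref{prof}.

Several questions remain open. The logarithmic losses prevent the method from showing that the rescaled height function converges. The relation with the KPZ scaling function is not decided, although by Corollary~\ref{C1} it is now enough to settle it for one representation of each $SU(N)$. For the other simple Lie algebras, a substitute for the multiplicity-free formula \eqref{Rmat} would be needed.

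\appendix

\section{Concentration of the singular values}

\begin{lemma}\label{Lconc}
Let $P$ be a positive word, and let $M$ be the product, over its letters, of the Lax operators of the line $V_{a,s}(u+\ih)$, with $u\in\R$. Then, for $T$ large,
\[
\La_A\big(e^{-\mu^P_{a,s}(u)}M\big)\le1\qquad\text{with}\qquad A=\ln^2T\sqrt{1+v^P_s(u)} .
\]
\end{lemma}

\Proof
We first show that $|M|$ hardly depends on the auxiliary space. Take two copies $1,2$ of that space. By Lemma~\ref{LN}, $(M_1^\dagger)^{-1}M_2$ is the product of the Lax operators of $V_{a,s}(u-\ih)\otimes V_{a,s}(u+\ih)$. By Lemma~\ref{LT}, one tame conjugation makes all of these block triangular, with unitary diagonal blocks. The off-diagonal block of their product grows at most linearly with the number of letters. So $(M_1^\dagger)^{-1}M_2$ and its inverse have norm at most $T^C$, which means that
\[
T^{-C}M_1^\dagger M_1\le M_2M_2^\dagger\le T^CM_1^\dagger M_1 .
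\]
Take the partial trace over the copy $2$. It gives an operator $e^{2Z_P}$, acting on the sites only, such that $Me^{-Z_P}$ and its inverse have norm at most $T^C$. The logarithm is operator monotone, so $\|\ln|M|-Z_P\|\le C\ln T$.

If $P$ consists of two cons. blocks $P_1,P_2$, then $e^{Z_{P_2}}$ commutes with all operators attached to $P_1$. Hence $Me^{-Z_{P_1}-Z_{P_2}}$ and its inverse also have norm at most $T^C$, and
\begin{equation}\label{add}
\|Z_P-Z_{P_1}-Z_{P_2}\|\le C\ln T .
\end{equation}

Cut $P$ into at most $1+v^P_s(u)$ consecutive blocks, each having $v_s(u)\le2$. Let $L'$ be a Lax operator, rescaled so that $\tr\ln|L'|=0$. By \eqref{local}, $\ln\tr|L'|^{\pm2}$ is at most $C$ times the contribution of its letter to $v_s(u)$. By Schur's lemma, the partial trace of an invariant operator over a site is a scalar. These traces are therefore multiplicative, and the rescaled product $M'$ over a block has $\tr|M'|^{\pm2}\le C$. Thus $\|Z-\tr Z\|_q\le C(q+\ln T)$ for each block.

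Merge the blocks pairwise along a balanced binary tree. Then $Z_P$ is the sum of the $Z$'s of the blocks and of the errors \eqref{add} at the nodes. The terms of a given level act on disjoint sets of sites, so they are independent commuting random variables. Apply the Marcinkiewicz--Zygmund inequality at each level and sum the resulting geometric series. For $q=\ln T$, this gives
\[
\big\|\ln|M|-\mu^P_{a,s}(u)\big\|_q\le C\ln^{3/2}T\,\sqrt{1+v^P_s(u)} .
\]
By Markov's inequality, the quantity to be estimated is at most $A\,(C/\sqrt{\ln T})^{\ln T}\le1$. \qed

\section{A few auxiliary bounds}

\subsection{Words with small parameters}

\begin{lemma}\label{Lsmall}
Let $\omega$ be a fixed word in the letters of one representation, whose moments vanish up to order $j\ge0$. Then $\|\cJ_Q^{\omega(c)}\|=\mathrm O(|c|^{j+1})$ as $c\to0$.
\end{lemma}

\Proof
The positive and negative parts of $\omega(c)$ have the same size $n$. Let $\mathbf c,\mathbf c'\in\R^n$ list their parameters. For a permutation $\tau$, let $\check\cR_\tau(\mathbf c)$ be the corresponding product of gates $\sP\sR$. It is holomorphic near $\mathbf c=0$, where it equals $1$, and it commutes with the total charge. It also obeys $\check\cR_{\tau'\tau}(\mathbf c)=\check\cR_{\tau'}(\tau\mathbf c)\check\cR_\tau(\mathbf c)$. Hence its average $F(\mathbf c)$ over $\tau$ is invertible near $0$, and $F(\tau\mathbf c)\check\cR_\tau(\mathbf c)=F(\mathbf c)$.

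Let $\mathsf X(\mathbf c,\mathbf c')$ be the product of gates that exchanges the two blocks. The operator
\[
\big(F(\mathbf c')\otimes F(\mathbf c)\big)\,\mathsf X(\mathbf c,\mathbf c')\,\big(F(\mathbf c)\otimes F(\mathbf c')\big)^{-1}
\]
is symmetric in $\mathbf c$ and in $\mathbf c'$, so it is a holomorphic function of their power sums. It equals $1$ when $\mathbf c=\mathbf c'$, since exchanging two equal letters acts trivially. For $\omega(c)$, it is therefore $1+\mathrm O(|c|^{j+1})$. The factors $F\otimes F$ commute with the charge $\Sigma$ of the first $n$ sites. By \eqref{hol}, $\|\cJ_Q^{\omega(c)}\|=\|[\mathsf X,\Sigma]\|=\mathrm O(|c|^{j+1})$. \qed

\subsection{The overlap of two monodromy matrices}

\begin{lemma}\label{Lover}
Let $z,z'\ge1$ and $\theta=\arctan(1/z)$. Let $M(z)=\wh L_Y\cdots\wh L_1$, where $\wh L_x=e^{\ii\theta(\sP_x-1/N)}$ and $\sP_x$ exchanges the site $x$ with the auxiliary space. Let $O$ be the normalised auxiliary trace of $M(z)^\dagger M(z')$. Then
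\[
\|O\|_2^2\ge N^{-2},\qquad|\tr O|^2=\beta^Y,\qquad\beta=1-\frac{(1-N^{-2})(z-z')^2}{(1+z^2)(1+z'^2)} .
\]
Further, cut the sites into consecutive blocks of length at most $\ell\le z^2$. Let $\wt M(z)$ be the ordered product, over the blocks, of $\exp\big\{\ii\theta\sum_x(\sP_x-1/N)\big\}$, multiplied by a suitable phase. Then $\|M(z)-\wt M(z)\|_2\le Cz^{-2}\sqrt{Y\ell}$.
\end{lemma}

\Proof
Up to a phase, $\wh L=(z+\ii\sP)/\sqrt{1+z^2}$. For an auxiliary matrix $X$, the normalised auxiliary trace of $(z-\ii\sP)X(z'+\ii\sP)$ is
$zz'\tr X+\big(1+\ii\frac{z-z'}N\big)X$, where the last $X$ acts on the site. Removing the site $1$ gives the formula for $\tr O$. It also gives, for $\alpha_Y=\|O\|_2^2$,
\[
\alpha_{Y}=\beta\alpha_{Y-1}+\beta'(1-\alpha_{Y-1}),\qquad\beta'=\frac{1+(z-z')^2/N^2}{(1+z^2)(1+z'^2)} .
\]
Since $\alpha_0=1$, $\beta\ge\beta'$ and $(N^2-1)\beta'\ge1-\beta$, one has $\alpha_Y\ge N^{-2}$ by induction.

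Consider one block, of length $\ell_b$, with exact and approximate products $M_b$ and $\wt M_b$. Put $A_x=\ii\theta(\sP_x-1/N)$, and let $M_{<x}$ be the product over the sites of the block that precede $x$. Then
\[
M_b-1-\sum_xA_x=\sum_xA_x(M_{<x}-1)+\mathrm O(\theta^2\ell_b).
\]
The terms of the last sum are orthogonal, and the same argument gives $\|M_{<x}-1\|_2\le C\theta\sqrt{\ell_b}$. So the right-hand side has $L^2$ norm at most $C\theta^2\ell_b$. The same bound holds for $\wt M_b-1-\sum A_x$, by a fourth moment estimate. Hence $\|M_b-\wt M_b\|_2\le C\theta^2\ell_b$.

By Schur's lemma, $\tr(M^\dagger\wt M)$ is, up to the phase, the product of the $\tr(M_b^\dagger\wt M_b)$. Choosing the phase so that it is non-negative, one gets
\[
\|M-\wt M\|_2^2=2-2\prod_b|\tr(M_b^\dagger\wt M_b)|\le\sum_b\|M_b-\wt M_b\|_2^2\le C\theta^4Y\ell .
\]
\qed

\begin{thebibliography}{99}\small
\bibitem{Bax} R.~J.~Baxter, \emph{Solvable eight-vertex model on an arbitrary planar lattice}, Phil. Trans. R. Soc. A {\bf 289} (1978), 315.
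\bibitem{Bul} V.~B.~Bulchandani, \emph{Kardar--Parisi--Zhang universality from soft gauge modes}, Phys. Rev. B {\bf 101} (2020), 041411.
\bibitem{BGI} V.~B.~Bulchandani, S.~Gopalakrishnan and E.~Ilievski, \emph{Superdiffusion in spin chains}, J. Stat. Mech. (2021), 084001.
\bibitem{DGIV} J.~De Nardis, S.~Gopalakrishnan, E.~Ilievski and R.~Vasseur, \emph{Superdiffusion from emergent classical solitons in quantum spin chains}, Phys. Rev. Lett. {\bf 125} (2020), 070601.
\bibitem{DdV} C.~Destri and H.~J.~de Vega, \emph{Light-cone lattice approach to fermionic theories in 2D}, Nucl. Phys. B {\bf 290} (1987), 363.
\bibitem{D} B.~Doyon, \emph{Diffusion and superdiffusion from hydrodynamic projections}, arXiv:1912.01551.
\bibitem{DM} M.~Dupont and J.~E.~Moore, \emph{Universal spin dynamics in infinite-temperature one-dimensional quantum magnets}, Phys. Rev. B {\bf 101} (2020), 121106.
\bibitem{GV} S.~Gopalakrishnan and R.~Vasseur, \emph{Kinetic theory of spin diffusion and superdiffusion in XXZ spin chains}, Phys. Rev. Lett. {\bf 122} (2019), 127202.
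\bibitem{IDGVW} E.~Ilievski, J.~De Nardis, S.~Gopalakrishnan, R.~Vasseur and B.~Ware, \emph{Superuniversality of superdiffusion}, Phys. Rev. X {\bf 11} (2021), 031023.
\bibitem{IDMP} E.~Ilievski, J.~De Nardis, M.~Medenjak and T.~Prosen, \emph{Superdiffusion in one-dimensional quantum lattice models}, arXiv:1806.03288.
\bibitem{IQDB} E.~Ilievski, E.~Quinn, J.~De Nardis and M.~Brockmann, \emph{String-charge duality in integrable lattice models}, J. Stat. Mech. (2016), 063101.
\bibitem{KKMST} N.~Kitanine, K.~K.~Kozlowski, J.-M.~Maillet, N.~A.~Slavnov and V.~Terras, \emph{Thermodynamic limit of particle-hole form factors in the massless XXZ Heisenberg chain}, arXiv:1003.4557.
\bibitem{KP} A.~Kl\"umper and P.~A.~Pearce, \emph{Conformal weights of RSOS lattice models and their fusion hierarchies}, Physica A {\bf 183} (1992), 304.
\bibitem{K} K.~K.~Kozlowski, \emph{Form factors of bound states in the XXZ chain}, arXiv:1611.01489.
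\bibitem{K2} K.~K.~Kozlowski, \emph{Long-distance and large-time asymptotic behaviour of dynamic correlation functions in the massless regime of the XXZ spin-1/2 chain}, arXiv:1903.00207.
\bibitem{KRS} P.~P.~Kulish, N.~Yu.~Reshetikhin and E.~K.~Sklyanin, \emph{Yang--Baxter equation and representation theory I}, Lett. Math. Phys. {\bf 5} (1981), 393.
\bibitem{KNS} A.~Kuniba, T.~Nakanishi and J.~Suzuki, \emph{Functional relations in solvable lattice models I}, Int. J. Mod. Phys. A {\bf 9} (1994), 5215; \emph{T-systems and Y-systems in integrable systems}, J. Phys. A {\bf 44} (2011), 103001.
\bibitem{LR} E.~H.~Lieb and D.~W.~Robinson, \emph{The finite group velocity of quantum spin systems}, Commun. Math. Phys. {\bf 28} (1972), 251.
\bibitem{LZP} M.~Ljubotina, M.~\v Znidari\v c and T.~Prosen, \emph{Kardar--Parisi--Zhang physics in the quantum Heisenberg magnet}, Phys. Rev. Lett. {\bf 122} (2019), 210602.
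\bibitem{Mac} N.~J.~MacKay, \emph{Rational R-matrices in irreducible representations}, J. Phys. A {\bf 24} (1991), 4017.
\bibitem{MKP} M.~Medenjak, C.~Karrasch and T.~Prosen, \emph{Lower bounding diffusion constant by the curvature of Drude weight}, Phys. Rev. Lett. {\bf 119} (2017), 080602.
\bibitem{Mol} A.~Molev, \emph{Yangians and classical Lie algebras}, Amer. Math. Soc., 2007.
\bibitem{NT} M.~Nazarov and V.~Tarasov, \emph{On irreducibility of tensor products of Yangian modules}, Int. Math. Res. Not. (1998), 125.
\bibitem{O} S.~Okada, \emph{Applications of minor summation formulas to rectangular-shaped representations of classical groups}, J. Algebra {\bf 205} (1998), 337.
\bibitem{P} T.~Prosen, \emph{Lower bounds on high-temperature diffusion constants from quadratically extensive almost conserved operators}, arXiv:1310.8629.
\bibitem{Google} E.~Rosenberg et al., \emph{Dynamics of magnetization at infinite temperature in a Heisenberg spin chain}, Science {\bf 384} (2024), 48.
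\bibitem{UVGD} A.~Urilyon, R.~Vasseur, S.~Gopalakrishnan and J.~De Nardis, \emph{Anomalous diffusion and superdiffusion in integrable spin chains via a soliton gas mapping}, arXiv:2603.02171; J.~Kethepalli, A.~Urilyon and J.~De Nardis, \emph{Theory of anomalous diffusion and superdiffusion in integrable spin chains}, arXiv:2611.33274.
\bibitem{VZP} M.~Vanicat, L.~Zadnik and T.~Prosen, \emph{Integrable Trotterization: local conservation laws and boundary driving}, Phys. Rev. Lett. {\bf 121} (2018), 030606.
\bibitem{Wei} D.~Wei et al., \emph{Quantum gas microscopy of Kardar--Parisi--Zhang superdiffusion}, Science {\bf 376} (2022), 716.
\bibitem{Ye} B.~Ye, F.~Machado, J.~Kemp, R.~B.~Hutson and N.~Y.~Yao, \emph{Universal Kardar--Parisi--Zhang dynamics in integrable quantum systems}, Phys. Rev. Lett. {\bf 129} (2022), 230602.
\bibitem{Z} M.~\v Znidari\v c, \emph{Spin transport in a one-dimensional anisotropic Heisenberg model}, Phys. Rev. Lett. {\bf 106} (2011), 220601.
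\end{thebibliography}

\end{document}
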